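# Special subvarieties and Selmer groups of rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a theorem of Kolyvagin type for every special subvariety of codimension $c$ in a Shimura variety of abelian type and dimension $2c-1$ attached to a semisimple group. If the Abel–Jacobi class of the subvariety in an irreducible self-dual Galois representation is non-zero, then it spans the Bloch–Kato Selmer group. We assume purity, large Galois image and a condition on the prime, but nothing about the subgroup defining the subvariety. The result applies to Kudla's cycles on orthogonal Shimura varieties of any odd dimension. The proof rests on a norm relation at Taylor–Wiles primes which holds for all pairs of reductive groups.

## 1. Introduction

Kolyvagin [Kol90] showed that a Heegner point of infinite order forces the Selmer group of an elliptic curve to have rank one. The same is expected in higher dimension. Special cycles of codimension $c$ on a Shimura variety of dimension $2c-1$ should be governed by first derivatives of $L$-functions. By the Beilinson–Bloch–Kato conjecture, such a cycle should then generate the Selmer group whenever its class is non-zero.

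This expectation has been studied one family at a time, by two methods. The first constructs an Euler system over ring class fields, as in [Cor18], [GS23], [Dis23], [LS24] and [CFL24]. It needs cycles whose fields of definition grow along an abelian tower. The second uses level raising and the supersingular locus, as in [LT20] and [LTXZZ22]. It needs a new reciprocity law for each family.

Kudla's cycles on the Shimura varieties of $\mathrm{SO}(2n-1,2)$ are a basic open case. They are the natural cycles attached to symplectic motives of rank $2n$. They come with no ring class tower, and the associated periods do not factor. The closest result we know is due to Sweeting [Swe25], who treats $n=2$ over $\mathbb Q$ by level raising.

In this article we treat all special subvarieties at once. The argument does not examine the reduction of the cycle at any prime, and it uses neither sphericity nor multiplicity one.

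### 1.1. Main result

Let $(G,X)$ be a Shimura datum of abelian type with $G$ semisimple. Suppose that its varieties $\mathrm{Sh}_K$ have odd dimension $d=2c-1$. Fix a sufficiently small level $K=\prod K_\ell$ and a finite set $S_0$ of bad primes as in §2.2. Let $p\notin S_0$, and let $E/\mathbb Q_p$ be a finite extension with ring of integers $\mathcal O$ and residue field $k$. We write $\Gamma_F$ for the absolute Galois group of a field $F$.

Let $\mathbb T$ be the $\mathcal O$-algebra of spherical Hecke operators away from $S_0\cup\{p\}$. Let $\theta:\mathbb T\to\mathcal O$ be an eigensystem with maximal ideal $\mathfrak m$, and put
$$M_0=H^d(\mathrm{Sh}_{K,\overline{\mathbb Q}},\mathcal O(c))_{\mathfrak m}.$$
Suppose that $\rho:\Gamma_{\mathbb Q}\to{}^CG(\mathcal O)$ is attached to $\theta$, and let $V$ be the representation defined by $\rho$ and the Hodge cocharacter (§2.1). We assume the following.

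* **(H1)** The image of $\rho$ contains the image $\hat G^+$ of $\hat G^{\rm sc}(\mathbb Z_p)$.
* **(H2)** $V$ is de Rham above $p$, and its Weil–Deligne representations are pure of weight $-1$ at all finite places.
* **(H3)** $H^i(\mathrm{Sh}_{K,\overline{\mathbb Q}},k)_{\mathfrak m}=0$ for $i\ne d$, and $\mathbb T$ acts on $M_0$ through $\theta$.

By (H3), a cycle $Z$ of codimension $c$ defined over $F$ has a class $\mathrm{AJ}(Z)\in H^1(F,M_0)$.

**Theorem A.** *There is a constant $p_0$, depending only on $(G,X)$, with the following property. Assume $p>p_0$ and (H1)–(H3). Let $Z$ be a special subvariety of codimension $c$ with field of definition $F$. Let $W$ be an absolutely irreducible $E$-representation of $\Gamma_{\mathbb Q}$, and let $f:M_0\to W$ be $\mathcal O[\Gamma_F]$-linear. If*
$$z_W=\mathrm{cor}_{F/\mathbb Q}\,f_*\mathrm{AJ}(Z)$$
*is non-zero, then*
$$H^1_f(\mathbb Q,W^*(1))=\mathrm{Hom}_{\Gamma_{\mathbb Q}}(W,W^*(1))\cdot z_W .$$
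*In particular, if $W\cong W^*(1)$, then $H^1_f(\mathbb Q,W)$ is the line spanned by $z_W$.*

So for self-dual $W$, the classes of all special subvarieties together span at most a line. They all vanish when the Selmer rank exceeds one.

For compact orthogonal varieties, only the image hypothesis remains. Let $F\neq\mathbb Q$ be totally real. Let $G$ be the restriction to $\mathbb Q$ of a special orthogonal group over $F$ which has signature $(2n-1,2)$ at one real place and is definite at the others. Let $\Pi$ be a cuspidal representation of $\mathrm{GL}_{2n}(\mathbb A_F)$ of symplectic type, cohomological with trivial coefficients. It defines an eigensystem $\theta$ and representations $V_{\mathfrak p}\cong V_{\mathfrak p}^*(1)$ of $\Gamma_F$, indexed by the primes $\mathfrak p\mid p$ of its coefficient field.

**Corollary B.** *Fix $K$. The following holds for all but finitely many $\mathfrak p$. Suppose that the Galois image on the sum of the $[F:\mathbb Q]$ conjugates of $V_{\mathfrak p}$ contains $\mathrm{Sp}_{2n}(\mathbb Z_p)^{[F:\mathbb Q]}$ in suitable integral bases. Let $Z$ be an $F$-rational linear combination of special subvarieties of codimension $n$, such as a Kudla cycle. If some $\Gamma_F$-map $M_0\to V_{\mathfrak p}$ sends $\mathrm{AJ}(Z)$ to a non-zero class, then $\dim H^1_f(F,V_{\mathfrak p})=1$.*

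*Remark 1.1.* We do not prove that these classes are non-zero, nor do we relate them to $L$-functions. Hypothesis (H1) excludes transfers from smaller groups. In their own settings, several of the works cited above allow smaller images.

### 1.2. Our approach

We let the Galois representation vary and keep the field of definition fixed. Let $q$ be a prime at which $G$ splits, let $I\subset G(\mathbb Q_q)$ be an Iwahori subgroup, and put $U_\lambda=[I\lambda(q)I]$ for a dominant cocharacter $\lambda$.

**Theorem C** (Theorem 3.1). *Let $H\subset G$ be any connected reductive subgroup. There is a non-zero integral combination $P$ of the $U_\lambda$, independent of $q$, with the following property. If $I'\subset I$ is open and normal and $I/I'$ is a cyclic $p$-group with $p\ne q$, then $P$ maps $C_c(H(\mathbb Q_q)\backslash G(\mathbb Q_q)/I,\mathbb Z)$ into the image of the trace from level $I'$.*

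It follows that a fixed non-zero multiple of $\mathrm{AJ}(Z)$ lifts to the first order deformations of $V$ produced by Taylor–Wiles primes. Global reciprocity turns these lifts into an identity between $\mathrm{AJ}(Z)$ and an arbitrary dual Selmer class. Evaluating the identity on commutators shows that the two classes are proportional.

The proof of Theorem C recognizes traces by a divisibility condition at stabilizers. This test is due to Shah [Sha24a, §3.5], who combined it with a calculation modulo $q-1$ to treat a non-spherical pair in [Sha24b]. We verify the divisibility by the fixed point method of [TV16] and [Ven19]. For spherical pairs, norm relations involving $U$-operators at $p$ are due to Loeffler [Loe21].

The use of Taylor–Wiles primes to produce ramified adjoint classes goes back to Wiles [Wil95, Chapter 3]; see also [KP26]. A related bound, obtained by deforming Heegner classes along tame ring class characters, appears in [OAI26]. Our main external input is the work of Daniels, van Hoften, Kim and Zhang [DHKZ26], recalled in §2.2.

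### 1.3. Outline

Part 1 states the intermediate results and deduces Theorem A and Corollary B from them. The norm relation is in §3, the deformations are in §4, and the Selmer groups are bounded in §5. Part 2 supplies the postponed proofs.

# Part 1. Statements of results

## 2. General notation

We enlarge $E$ when convenient. In particular, we assume that $\mathcal O$ contains the square roots of all elements of $\mathbb Z_p^\times$. Frobenius elements are geometric, and the cohomology of a variety is taken over $\overline{\mathbb Q}$.

### 2.1. The dual group

Let $\hat T\subset\hat G$ be the dual torus and dual group over $\mathbb Z_p$, and let $\hat{\mathfrak t}\subset\hat{\mathfrak g}$ be their Lie algebras over $E$. Put $\Lambda=X^*(\hat T)$. Let $\mathsf W$ be the Weyl group, and let $2\varrho$ be the sum of the positive coroots of $\hat G$.

The $C$-group ${}^CG$ of [BG14] has identity component
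$$\hat G'=(\hat G\times\mathbb G_m)/\langle(2\varrho(-1),-1)\rangle .$$
We say that $\rho$ is *attached to $\theta$* if the following hold:

* it induces the Galois action on the root datum;
* it is unramified outside $S_0\cup\{p\}$;
* its composite with $(g,u)\mapsto u^2$ is the cyclotomic character;
* at each $\ell\notin S_0\cup\{p\}$ where $G$ splits, the semisimple part of Frobenius is conjugate to $(t_\ell,\ell^{-1/2})$, where $t_\ell$ is the Satake parameter of $\theta$.

Let $r$ be the minuscule representation of $\hat G$ defined by the Hodge cocharacter. Conventions in the literature differ by a dual, and we take the one for which (F2) and (F3) below hold. As $d$ is odd, $r$ extends to $\hat G'$ with $\mathbb G_m$ acting by scalars. The lattice $V=r\circ\rho$ is a representation of an open subgroup of $\Gamma_{\mathbb Q}$.

Let $\Xi\subset\Lambda\setminus\{0\}$ be the set of Galois conjugates of the weights of $r$. Since $G$ has no compact $\mathbb Q$-factor, every simple factor of $\hat G$ acts non-trivially on some conjugate of $r$. Hence $\mathsf W$ acts faithfully on $\Xi$, and each root is a difference of two elements of $\Xi$.

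Call $t\in\hat T(\mathcal O)$ *regular* if the values $\lambda(t)$, for $\lambda\in\Xi$, are distinct in $k$. Then no root kills the reduction of $t$, and $\hat T\to\hat T/\mathsf W$ is étale there.

We choose $p_0\ge3$ larger than the orders of the centre of $G$ and of the automorphism group of its root datum. We also take it so large that the image of $\hat T^{\rm sc}(\mathbb Z_p)$ contains a regular element for every $p>p_0$.

### 2.2. Cohomology of Shimura varieties

Choose $S_0\ni2$ so that $K_\ell$ is hyperspecial outside $S_0$ and the components of $K$ at $S_0$ force neatness. Enlarge $S_0$ so that, away from it, the integral canonical model of $\mathrm{Sh}_K$ ([Kis10], [Lov17]) is the complement of a relative normal crossings divisor in a smooth proper scheme.

Let $L/\mathbb Q$ be a finite Galois extension that splits $G$ and contains the reflex field. Let $q\notin S_0\cup\{p\}$ split in $L$, and let $K'=K^qK'_q\subset K$ be open. Put $\mathcal H^i=H^i(\mathrm{Sh}_{K'},\overline{\mathbb Q}_p(c))$. We use the following facts.

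* **(F1)** $\mathcal H^i$ is crystalline above $p$. It is unramified outside $S_0\cup\{p,q\}$, with weights $\ge i-2c$.
* **(F2)** Let $\ell\notin S_0\cup\{p\}$ split in $L$, with $K'_\ell=K_\ell$. Frobenius at a place above $\ell$ is a root of $\prod_\lambda(X-\ell^{-1/2}e^\lambda)$ on $\mathcal H^i$. Here $\lambda$ runs over the weights of $r$, and the coefficients act through the Satake isomorphism.
* **(F3)** Let $\chi$ be a smooth character of a split maximal torus of $G(\mathbb Q_q)$. In $\mathcal H^i$, take the generalized eigenspace of the Bernstein centre belonging to the normalized principal series of $\chi$. Each irreducible subquotient of this space under the Weil group at a place above $q$ corresponds, by class field theory, to $(\chi\circ\lambda)|\cdot|^{1/2}$ for a weight $\lambda$ of $r$.

For (F1), the cover $\mathrm{Sh}_{K'}\to\mathrm{Sh}_K$ is finite étale on integral models away from $S_0\cup\{q\}$. By Abhyankar's lemma and toroidal resolution, $\mathrm{Sh}_{K'}$ has a compactification of the same kind at those primes. Now apply base change, Deligne's bounds on weights, and [Fal89].

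Fact (F2) is the Eichler–Shimura relation proved in [DHKZ26]. Fact (F3) is the compatibility with Fargues–Scholze parameters proved there, together with [FS21, Theorem I.9.6] for principal series. The Hodge type cases are [DHKZ24, Theorems II and III].

For a $\Gamma_L$-module $N$ we write $\mathbf N=\mathrm{Ind}_L^{\mathbb Q}N$, and we identify $H^1(L,N)$ with $H^1(\mathbb Q,\mathbf N)$. Changing the place of $L$ conjugates the weights of $r$. So (F2) and (F3) hold for the induced cohomology with $\lambda$ running over $\Xi$.

### 2.3. The special subvariety

By definition, $Z$ comes from a Shimura subdatum $(H,X_H)$, an element $g_0\in G(\mathbb A_f)$, and a component $Z^\circ$ of $\mathrm{Sh}_U(H)$, where $U=H(\mathbb A_f)\cap g_0Kg_0^{-1}$. We replace $Z$ by the pushforward of $Z^\circ$ under translation by $g_0$. This is a positive multiple of it.

Choose a maximal $\mathbb Q$-torus of $G$ through which a point of $X_H$ factors, and let $L_0$ be its splitting field. Then $L_0$ contains both reflex fields, and its degree is prime to $p$. By [Del79], $Z^\circ$ is defined over a finite abelian extension $L$ of $L_0$. We take $L$ Galois over $\mathbb Q$ and fix it from now on.

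The group $\hat G^+$ is perfect and is generated by pro-$p$ subgroups. Hence $\hat G^+\subset\rho(\Gamma_L)$, and $\rho(\Gamma_L)$ is Zariski dense in $\hat G'$. Moreover $V\otimes k$ is absolutely irreducible for $\Gamma_L$: a regular element separates the weight lines, and $\mathsf W$ permutes them transitively.

Choose $h\in\mathbb T$ acting on $H^*(\mathrm{Sh}_K,\mathcal O)$ as the projector to the $\mathfrak m$-part. Then $hZ$ is cohomologically trivial by (H3), and $\mathrm{AJ}(Z)$ is the $\mathfrak m$-part of its Abel–Jacobi class. This does not depend on $h$.

Fix a finite set $S\supset S_0\cup\{p\}$ containing the primes ramified in $L$, the primes occurring in $h$, and the primes where $g_{0,\ell}\notin K_\ell$.

### 2.4. Galois cohomology

We use the local conditions of [BK90], with $H^1_g=H^1$ away from $p$. Put $\Gamma_\infty=\ker(\rho|_{\Gamma_L})$.

* **(F4)** Abel–Jacobi classes lie in $H^1_g$ [NN16, Theorem B]. A de Rham extension of semistable representations is semistable [Ber02, §6].
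* **(F5)** Let $N$ be a lattice representation of the Galois group of a $p$-adic field. Suppose that every $N/p^j$ is a subquotient of a lattice in a semistable representation with Hodge–Tate weights in a fixed interval. Then $N[1/p]$ is semistable [Liu07].
* **(F6)** Let $N$ be de Rham at $p$ and a successive extension of representations that are pure of negative weight at all finite places. Then $H^1_f(\mathbb Q_\ell,N)=0$ for $\ell\ne p$, and $H^1_f(\mathbb Q_p,N)=D_{\rm dR}(N)/\mathrm{Fil}^0$. For $N^*(1)$ we have $H^1_f=H^1_g$ at all finite places.
* **(F7)** Let $N$ be an $E$-representation of $\Gamma_{\mathbb Q}$ whose restriction to $\Gamma_L$ comes from an algebraic representation of $\hat G'$ without invariants. Then $H^1(\Gamma_L/\Gamma_\infty,N)=0$, and $H^1(\mathbb Q,N)$ injects into $\mathrm{Hom}(\Gamma_\infty,N)$.

Fact (F6) follows from [BK90, §3], because purity gives $H^0(\mathbb Q_\ell,N)=0$ and $D_{\rm cris}(N)^{\varphi=1}=0$. For (F7), the Lie algebra of $\rho(\Gamma_L)$ is reductive, and it acts on $N$ semisimply and without invariants. Its cohomology therefore vanishes, and Lazard's comparison applies.

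## 3. Norm relations

Let $q$ be a prime at which $G$ splits. Choose a split model over $\mathbb Z_q$, with Borel subgroup $TN$ and corresponding Iwahori subgroup $I$. For $q\notin S_0$ we use the model given by $K_q$. An embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_q$ identifies $X_*(T)$ with $\Lambda$. For dominant $\lambda$ and $\lambda'$ we have $U_\lambda U_{\lambda'}=U_{\lambda+\lambda'}$.

**Theorem 3.1.** *Let $H\subset G$ be a connected reductive subgroup and let $e\geq1$. There exist an integer $e_0\ge1$, a finite set $\Sigma\subset\Lambda\setminus\{0\}$, and a dominant $\lambda_0$ with $\lambda_0+\Sigma$ dominant, all independent of $p$ and $q$, such that*
$$P=e_0\prod_{\kappa\in\Sigma}(U_{\lambda_0+\kappa}-U_{\lambda_0})$$
*has the following property. Let $H^\natural\subset H(\mathbb Q_q)$ be a closed subgroup containing all $e$-th powers, and put $\mathcal X=H^\natural\backslash G(\mathbb Q_q)$. Let $s:I\to\Delta$ be a continuous surjection onto a cyclic $p$-group, with $p\ne q$. Then for every $\phi\in C_c(\mathcal X/I,\mathbb Z)$, the function $P\phi$ is the trace of an element of $C_c(\mathcal X/\ker s,\mathbb Z)$.*

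The proof is in §6.

We return to $Z$. The group $H(\mathbb A_f)$ acts on the components of its Shimura tower through an abelian quotient [Del79, §2.1]. It therefore acts on the finite set $\pi_0(\mathrm{Sh}_U(H))$. Choose $e$ so that $e$-th powers act trivially on this set, and fix the corresponding $P$.

For $q\notin S$ split in $L$, let
$$\mathrm{Sh}_1\xrightarrow{\ \pi_1\ }\mathrm{Sh}_0\xrightarrow{\ \pi_0\ }\mathrm{Sh}_K$$
be the varieties of levels $K^q\ker s$, $K^qI$ and $K$.

**Corollary 3.2.** *There is an $L$-rational cycle $Z_1$ on $\mathrm{Sh}_1$ with $\pi_{1*}Z_1=P\pi_0^*Z$.*

*Proof.* We may assume $g_{0,q}=1$. Let $Z_\infty$ be the preimage of $Z^\circ$ in the tower for $H$ with infinite level at $q$. Let $H^\natural\subset H(\mathbb Q_q)$ be its stabilizer.

Let $J\subset G(\mathbb Q_q)$ be compact open. Send the characteristic function of $H^\natural\gamma J$ to the pushforward of $Z_\infty/(H^\natural\cap\gamma J\gamma^{-1})$ under translation by $g_0\gamma$. This defines a map from $C_c(\mathcal X/J,\mathbb Z)$ to the $L$-rational cycles on $\mathrm{Sh}_{K^qJ}$.

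The centres of $G(\mathbb R)$ and $H(\mathbb R)$ are compact and $K^q$ is neat. So the level subgroups act freely on both towers. The double coset formula for fibre products (see [Loe21, §2]) then shows that these maps commute with pullbacks, traces and Hecke operators at $q$. The characteristic function of $H^\natural K_q$ maps to $Z$. Apply Theorem 3.1 to it. ∎

## 4. Deformations at Taylor–Wiles primes

**Lemma 4.1.** *There is an isomorphism $M_0\cong V^m$ of $\mathcal O[\Gamma_L]$-modules for some $m$.*

The proof is in §7.1. We fix such an isomorphism.

*Notation 4.2.* Let $\mathfrak E=\mathrm{Ind}_L^{\mathbb Q}\mathrm{End}(V)$. It is the direct summand of $\mathrm{End}(\mathbf V)$ formed by the block diagonal maps. The action of $\hat G$ on the conjugates of $r$ embeds $\hat{\mathfrak g}$ in $\mathfrak E_E$, compatibly with $\mathrm{Ad}\circ\rho$. Put $\mathfrak g=\hat{\mathfrak g}\cap\mathfrak E$.

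Let $\Omega$ be the set of $g\in\Gamma_L$ having $|\Xi|$ distinct eigenvalues on $\mathbf V\otimes\bar k$. It is open, stable under conjugation, and a union of cosets of $\Gamma_\infty$.

Fix a regular $t\in\hat T(\mathbb Z_p)\cap\hat G^+$ with $\lambda(t)\ne1$ for all $\lambda\in\Xi\cup\Sigma$. Such a $t$ exists because residue discs are Zariski dense. Put
$$a=e_0\prod_{\kappa\in\Sigma}\lambda_0(t)(\kappa(t)-1)\ne0 .$$

A *Taylor–Wiles prime of level $n$* is a prime $q\notin S$ split in $L$, together with a Frobenius element $\Phi$ satisfying $\rho(\Phi)\equiv t\pmod{p^n}$. Such a prime satisfies $q\equiv1\pmod{p^n}$.

Let $\Delta=\langle\delta\rangle$ be cyclic of order $p^n$. Put $A=\mathcal O/p^n$ and $\epsilon=\delta-1$, so that $\mathcal O[\Delta]/(p^n,\epsilon^2)$ is the ring of dual numbers $A[\epsilon]$.

Suppose that $M$ is a free $\mathcal O[\Delta]$-module with an action of $\Gamma_L$ and with $M/\epsilon M=M_0$. Choose an $A[\epsilon]$-linear identification $M\otimes A[\epsilon]\cong(M_0/p^n)[\epsilon]$ and induce it. Then $g\in\Gamma_{\mathbb Q}$ acts on $\mathbf M\otimes A[\epsilon]$ as $(1+\epsilon\xi(g))g$. Here $\xi=(\xi_{ij})$ is an $m\times m$ matrix of cocycles with values in $\mathfrak E/p^n$.

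**Proposition 4.3.** *Let $q$ be a Taylor–Wiles prime of level $n$, and let $x\in X_*(\hat T)\subset\hat{\mathfrak t}$ be primitive. There exist such a module $M$ and a class $\tilde z\in H^1(L,M)$ with the following properties.*

1. *The image of $\tilde z$ in $H^1(L,M_0/p^n)$ is $a\,\mathrm{AJ}(Z)$.*
2. *The extension defined by $\tilde z$ is unramified outside $S\cup\{q\}$. It is semistable above $p$, with Hodge–Tate weights in $[-d,d]$.*
3. *There is an element $\iota$ generating the pro-$p$ quotient of inertia at $q$ such that $\xi_{ii}(\iota)=x$ for all $i$, and $\xi_{ij}(\iota)=0$ for $i\neq j$.*
4. *For all $g\in\Omega$, we have $\xi_{ij}(g)\in\mathfrak g+(g-1)\mathfrak E$ modulo $p^n$.*

The proof is in §7.2.

## 5. Selmer groups

Fix a cocycle $z=(z_1,\dots,z_m):\Gamma_{\mathbb Q}\to\mathbf V^m$ representing $a\,\mathrm{AJ}(Z)$. Let $\mathcal E=\mathbf V^m\oplus\mathcal O\mathbf 1$ be the extension with $g\mathbf 1=\mathbf 1+z(g)$. It is de Rham by (F4). It is unramified outside $S$, since there is no non-zero Frobenius-equivariant map from $\mathbb Z_p(1)$ to a lattice of weights $\ge-1$.

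Define
$$Y=\{y\in\mathrm{Hom}(\mathcal E,\mathbf V):\ y|_{\mathbf V^m}\in\mathfrak g^m\},\qquad Y'=Y_E^*(1).$$
There are exact sequences
$$0\to\mathbf V\to Y\to\mathfrak g^m\to0,\qquad 0\to\hat{\mathfrak g}^*(1)^m\to Y'\to\mathbf V_E^*(1)\to0. \tag{5.1}$$
The representation $\hat{\mathfrak g}$ is a direct summand of $\mathrm{End}(\mathbf V_E)$, so it is pure of weight $0$. Hence (F6) applies to each term of the second sequence.

Let $\sigma\in\Gamma_L$ satisfy $\rho(\sigma)=t$. Then $\sigma-1$ is invertible on $\mathbf V_E$. So for $x\in\hat{\mathfrak t}$ and $1\le i\le m$, there is a unique $\sigma$-fixed vector $y_i(\sigma,x)\in Y_E$ whose image in $\hat{\mathfrak g}^m$ is $x$ in the $i$-th place and $0$ elsewhere.

**Proposition 5.1.** *For all such $\sigma$, $x$ and $i$, and every $\tilde b\in H^1_f(\mathbb Q,Y')$,*
$$\langle\tilde b(\sigma),y_i(\sigma,x)\rangle=0 .$$

The proof is in §8. In the rest of this section we may assume $m\ge1$, since otherwise $z_W=0$.

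**Corollary 5.2.** $H^1_f(\mathbb Q,\hat{\mathfrak g})=0$.

*Proof.* Let $\beta\in H^1_f(\mathbb Q,\hat{\mathfrak g}^*(1))$, and map it to $Y'$ through the first factor. Apply Proposition 5.1 to $\sigma$ and to $\gamma\sigma$, with $\gamma\in\Gamma_\infty$. Subtracting shows that $\beta(\gamma)$ annihilates $\hat{\mathfrak t}$. The span of $\beta(\Gamma_\infty)$ is Galois stable, hence $\hat G$-stable, and the conjugates of $\hat{\mathfrak t}$ span $\hat{\mathfrak g}$. So $\beta(\Gamma_\infty)=0$, and $\beta=0$ by (F7).

The Greenberg–Wiles formula now gives
$$\dim H^1_f(\mathbb Q,\hat{\mathfrak g})=\dim D_{\rm dR}(\hat{\mathfrak g})/\mathrm{Fil}^0-\dim H^0(\mathbb R,\hat{\mathfrak g}).$$
The Hodge–Tate weights come from a grading of the semisimple Lie algebra $\hat{\mathfrak g}$, so the first term is at most the number of positive roots. The fixed algebra of any involution of $\hat{\mathfrak g}$ has at least that dimension. ∎

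**Corollary 5.3.** *The map $H^1_f(\mathbb Q,Y')\to H^1_f(\mathbb Q,\mathbf V_E^*(1))$ is surjective.*

*Proof.* Let $b$ be a class in the target. By (F6), it lifts locally to $H^1_f(\mathbb Q_\ell,Y')$ for every $\ell$. Its obstruction in $H^2(\mathbb Z[1/S],\hat{\mathfrak g}^*(1)^m)$ is therefore locally trivial. By Poitou–Tate duality and Corollary 5.2, the obstruction vanishes. The same two results show that
$$H^1(\mathbb Z[1/S],\hat{\mathfrak g}^*(1))\to\bigoplus_{\ell\in S}H^1(\mathbb Q_\ell,\hat{\mathfrak g}^*(1))/H^1_f$$
is surjective. So a global lift of $b$ can be corrected to satisfy all the local conditions. ∎

*Proof of Theorem A.* Let $b\in H^1_f(\mathbb Q,\mathbf V_E^*(1))$ and choose a lift $\tilde b$ by Corollary 5.3. Let $g,h\in\Gamma_\infty$ and put $\gamma=ghg^{-1}h^{-1}$.

The group $\Gamma_\infty$ acts on $Y$ through the homomorphism $z$, so $\gamma$ acts trivially. Hence $y:=y_i(\sigma,x)$ equals $y_i(\gamma\sigma,x)$. Proposition 5.1, applied to $\sigma$ and $\gamma\sigma$, gives $\langle\tilde b(\gamma),y\rangle=0$. From $gh=\gamma hg$ we get
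$$\tilde b(\gamma)=(g-1)\tilde b(h)-(h-1)\tilde b(g).$$
Also $(g^{-1}-1)y=x\,z_i(g)\in\mathbf V_E$. Therefore
$$\langle b(h),x\,z_i(g)\rangle=\langle b(g),x\,z_i(h)\rangle\qquad(g,h\in\Gamma_\infty). \tag{5.2}$$
The elements $x$ satisfying (5.2) form a Galois stable subspace containing $\hat{\mathfrak t}$. So (5.2) holds for all $x\in\hat{\mathfrak g}$.

By Frobenius reciprocity, $f$ gives $\Gamma_{\mathbb Q}$-maps $f_i:\mathbf V_E\to W$. The cocycle $w=\sum f_i(z_i)$ represents a non-zero multiple of $z_W$. This class lies in $H^1_f$ by (F4) and (F6). By Zariski density, $W$ is an algebraic representation of $\hat G'$ and the $f_i$ commute with $\hat{\mathfrak g}$. The action of $\hat{\mathfrak g}$ on $W$ is non-zero, since $0\notin\Xi$.

Now let $b\in H^1_f(\mathbb Q,W^*(1))$. Apply (5.2) to $f_i^*b$ and sum over $i$. This gives
$$\langle b(h),x\,w(g)\rangle=\langle b(g),x\,w(h)\rangle .$$
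Let $N\subset W\oplus W^*(1)$ be the span of the pairs $(w(g),b(g))$ with $g\in\Gamma_\infty$. It is a subrepresentation, and it surjects onto $W$ by (F7). By bilinearity,
$$\langle b_2,xw_1\rangle=\langle b_1,xw_2\rangle\qquad\text{for all }(w_1,b_1),(w_2,b_2)\in N .$$
If $N$ contained $0\oplus W^*(1)$, then taking $w_2=0$ would give $\hat{\mathfrak g}W=0$, which is false. By irreducibility, $N$ is therefore the graph of an equivariant map $j:W\to W^*(1)$. The cocycle $b-j(w)$ vanishes on $\Gamma_\infty$, so its class is zero by (F7). The last assertion of the theorem follows from Schur's lemma. ∎

### 5.1. Orthogonal groups

*Proof of Corollary B.* Here $\hat G'$ is the group of tuples in $\mathrm{GSp}_{2n}^{[F:\mathbb Q]}$ with a common multiplier, and $r$ is the standard representation of one factor. By [BLGGT14, Theorem 2.1.1], $V_{\mathfrak p}$ is symplectic with cyclotomic multiplier, and it is pure at all finite places when $\Pi$ is unramified above $p$. Its conjugates define $\rho$. So (H2) holds, and (H1) is our assumption.

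The variety $\mathrm{Sh}_K$ is projective, so the Hecke operators act semisimply on its rational cohomology. Enlarge $S_0$ so that $\Pi$ is unramified outside it, and so that every eigensystem in this cohomology agreeing with $\theta$ almost everywhere agrees with it outside $S_0$.

For almost all $\mathfrak p$, the integral cohomology has no $p$-torsion and $\theta$ is congruent to no other eigensystem in it. By (F2), the $\theta$-part of $H^i(\mathrm{Sh}_K,E(n))$ has weight $-1$. It therefore vanishes unless $i=2n-1$. This proves (H3).

The representation $W=\mathrm{Ind}_F^{\mathbb Q}V_{\mathfrak p}$ satisfies $W\cong W^*(1)$, and it is absolutely irreducible by the assumption on the image. The cycle $Z$ is a combination of traces to $F$ of special subvarieties, so one of these has $z_W\ne0$. Theorem A and Shapiro's lemma finish the proof. ∎

# Part 2. Proofs

## 6. Fixed points on double cosets

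We first define the data in Theorem 3.1. Over $\overline{\mathbb Q}$, choose maximal tori $T_H\subset T_G$ of $H$ and $G$. For each set $\Psi$ of roots of $T_G$, put
$$D_\Psi=T_H\cap\bigcap_{\alpha\in\Psi}\ker\alpha .$$
Let $e_0=\prod_\Psi|\pi_0(D_\Psi)|$. Whenever $\dim D_\Psi>0$, choose a non-zero cocharacter $\kappa_\Psi$ of $D_\Psi$. Let $\Sigma$ be the union of the $\mathsf W$-orbits of the $e\kappa_\Psi$, and take $\lambda_0$ sufficiently dominant. Write $p^b$ for the $p$-part of $e_0$.

**Lemma 6.1.** *Suppose that $\tau_1\in T(\mathbb Z_q)$ has order $p^{b+1}$ and fixes $v\in\mathcal X$. Let $C$ be the connected centralizer of $\tau_1$ in $G$. Then some $\kappa\in\Sigma$ is central in $C$ and satisfies $v\kappa(q)=v$.*

*Proof.* Write $v=H^\natural g$ and $H_v=g^{-1}Hg$. Over $\overline{\mathbb Q}_q$, choose a maximal torus $T'$ of $H_v$ containing $\tau_1$, and a maximal torus $T''\supset T'$ of $G$. Then $T''\subset C$, and the centre $Z(C)$ is the intersection of the kernels of the roots of $(C,T'')$.

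The pair $(T',T'')$ is conjugate to $(T_H,T_G)$. Hence $D=T'\cap Z(C)$ is conjugate to some $D_\Psi$. The group $D$ contains $\tau_1$, whose order does not divide $e_0$. So $D$ has positive dimension, and it has a cocharacter $\kappa'$ conjugate to $\kappa_\Psi$.

Since $Z(C)\subset T$, we have $\kappa'\in\Lambda$. Conjugate cocharacters of $T$ are $\mathsf W$-conjugate, so $\kappa=e\kappa'$ lies in $\Sigma$. Finally $\kappa'(q)\in H_v(\mathbb Q_q)$, so its $e$-th power fixes $v$. ∎

**Lemma 6.2.** *If $\tau\in I$ has order $p^j$ and fixes $v\in\mathcal X$, then $p^j$ divides $(P\phi)(v)$.*

*Proof.* The factor $e_0$ settles the case $j\le b$, so assume $j>b$. The group $T(\mathbb Z_q)$ contains a Sylow $p$-subgroup of $I$, and $P\phi$ is $I$-invariant. Moving $v$ in its $I$-orbit, we may assume $\tau\in T(\mathbb Z_q)$.

Let $\tau_1$ be a power of $\tau$ of order $p^{b+1}$, and take $C$ and $\kappa$ from Lemma 6.1. The $U_\lambda$ commute, so $P\phi=e_0(U_{\lambda_0+\kappa}-U_{\lambda_0})\phi'$ for some $\phi'\in C_c(\mathcal X/I,\mathbb Z)$.

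For dominant $\lambda$, put $N_\lambda=\lambda(q)N(\mathbb Z_q)\lambda(q)^{-1}$. Then
$$(U_\lambda\phi')(v)=\sum_{u\in N_0/N_\lambda}\phi'(vu\lambda(q)).$$
The summand is invariant under $u\mapsto\tau u\tau^{-1}$. An orbit of $\langle\tau\rangle$ on which $\tau_1$ acts non-trivially has size divisible by $p^{j-b}$. Since $N_\lambda$ is a pro-$q$ group, a coset fixed by $\tau_1$ contains an element fixed by $\tau_1$, that is, an element of $C$. Hence
$$(U_\lambda\phi')(v)\equiv\sum_{u\in(N_0\cap C)/(N_\lambda\cap C)}\phi'(vu\lambda(q))\pmod{p^{j-b}} .$$
The element $\kappa(q)$ centralizes $C$ and fixes $v$. So the right side is the same for $\lambda=\lambda_0$ and $\lambda=\lambda_0+\kappa$. Subtract and multiply by $e_0$. ∎

*Proof of Theorem 3.1.* Let $v\in\mathcal X$ have stabilizer $J$ in $I$. The cyclic group $s(J)$ is generated by the image of an element of $J$ of $p$-power order. By Lemma 6.2, $|s(J)|$ divides $(P\phi)(v)$. The trace of the characteristic function of $v\ker s$ is $|s(J)|$ times that of $vI$. Summing over the finitely many $I$-orbits in the support of $P\phi$ gives the result. ∎

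## 7. Cohomology at Taylor–Wiles level

### 7.1. The base level

*Proof of Lemma 4.1.* The argument is of the kind developed by Nekovář [Nek18]. Let $\mathcal G$ be the Zariski closure of the image of $\Gamma_L$ in $\hat G'\times\mathrm{GL}(M_{0,E})$. It surjects onto $\hat G'$. By (F2), (H3) and Chebotarev, for each $(g,g')\in\mathcal G$ the characteristic polynomial of $r(g)$ kills $g'$.

In particular, the kernel $\mathcal U$ of $\mathcal G\to\hat G'$ is unipotent. A Levi decomposition makes $M_{0,E}$ a representation of $\hat G'$ all of whose weights are weights of $r$. As $r$ is minuscule, this representation is $r^m$.

Suppose $\mathcal U\ne1$. The centre of $\hat G'$ acts trivially on $\mathrm{Lie}\,\mathcal U\subset\mathrm{End}(r^m)$, so $\mathrm{Lie}\,\mathcal U$ has a non-zero vector $u$ of weight zero. Then $t\exp(u)$ is not semisimple on $M_{0,E}$, although it is killed by a polynomial with simple roots. This is impossible, so $M_{0,E}\cong V_E^m$.

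Residual irreducibility shows that $\mathcal O[\Gamma_L]\to\mathrm{End}(V)$ is surjective. Hence $M_0\cong V^m$. ∎

The same surjectivity gives $\mathrm{End}_{\Gamma_L}(M_0/p^n)=\mathrm{Mat}_m(A)$.

### 7.2. Proof of Proposition 4.3

Take $q^{1/2}\equiv1\pmod{p^n}$. Since $t$ is regular, the Satake parameter of $\theta$ at $q$ has a representative $t_q\in\hat T(\mathcal O)$ with $t_q\equiv t\pmod{p^n}$.

Choose $u\in\mathbb Z_q^\times$ generating $\mathbb F_q^\times$. Define $s:I\to T(\mathbb F_q)\to\Delta$ by
$$s(\lambda(u))=\delta^{\langle\lambda,x\rangle}\qquad(\lambda\in\Lambda).$$
It is surjective because $x$ is primitive.

Let $\mathbb T^q\subset\mathbb T$ omit the operators at $q$. Let $\mathfrak n$ be the maximal ideal of $\mathbb T^q[U_\lambda]$ generated by $\mathfrak m\cap\mathbb T^q$ and the elements $U_\lambda-\lambda(t)$. This algebra also acts at level $\ker s$, compatibly with $\pi_{1*}$ and with $\Delta$. Put
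$$M=H^d(\mathrm{Sh}_1,\mathcal O(c))_{\mathfrak n}.$$

**Freeness.** This step is standard; compare [KT17] and [Ven19]. The Iwahori–Hecke algebra over $k$ is $k[\Lambda\rtimes\mathsf W]$, and $H^i(\mathrm{Sh}_K,k)=H^i(\mathrm{Sh}_0,k)^{\mathsf W}$. The group $\mathsf W$ freely permutes the generalized $\Lambda$-eigenspaces belonging to the orbit of $t$. Hence pullback followed by projection is an isomorphism
$$H^i(\mathrm{Sh}_K,k)_{\mathfrak m}\cong H^i(\mathrm{Sh}_0,k)_{\mathfrak n}.$$
By (H3), both sides vanish for $i\ne d$. It follows that $M_0\cong H^d(\mathrm{Sh}_0,\mathcal O(c))_{\mathfrak n}$.

The centre $\mathcal O[\Lambda]^{\mathsf W}$ of the Iwahori–Hecke algebra acts on this module by evaluation at $t_q$. By étaleness, so does $\mathcal O[\Lambda]$. Thus $U_\lambda$ acts by the scalar $q^{\langle\lambda,\varrho\rangle}\lambda(t_q)$, and $P$ acts by a scalar congruent to $a$ modulo $p^n$.

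The complex $R\Gamma(\mathrm{Sh}_1,\mathcal O)_{\mathfrak n}$ is perfect over $\mathcal O[\Delta]$, and the trace identifies its derived coinvariants with $R\Gamma(\mathrm{Sh}_0,\mathcal O)_{\mathfrak n}$. By Nakayama's lemma, it is a free module placed in degree $d$. So $M$ is free over $\mathcal O[\Delta]$ and $M/\epsilon M\cong M_0$.

**Parts (1) and (2).** Take $Z_1$ from Corollary 3.2. Define $\tilde z$ from $Z_1$ as in §2.3, using a Hecke operator that projects to the $\mathfrak n$-part on both $\mathrm{Sh}_1$ and $\mathrm{Sh}_0$. Abel–Jacobi maps commute with finite étale correspondences. So $\tilde z$ maps to $P\cdot\mathrm{AJ}(Z)$ in $H^1(L,M_0)$, which proves (1).

The lattice $M$ has weights $\ge-1$ outside $S\cup\{q\}$, so $\tilde z$ is unramified there, as in §5. The assertion at $p$ follows from (F1) and (F4).

**Part (3).** Let $\iota$ be an element of inertia corresponding to $u$. The group $\Delta$ and the operators $q^{-\langle\lambda,\varrho\rangle}U_\lambda$ define an action of $T(\mathbb Q_q)$ on $\mathbf M$ which commutes with the Galois action. Let $\mathbf M_\chi\subset\mathbf M\otimes\overline{\mathbb Q}_p$ be a non-zero generalized eigenspace for it.

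Every irreducible representation of $G(\mathbb Q_q)$ contributing to $\mathbf M_\chi$ has $\chi$ in its normalized Jacquet module. So by (F3), the Weil group acts on $\mathbf M_\chi$ with constituents among
$$\psi_\lambda=(\chi\circ\lambda)|\cdot|^{1/2}\qquad(\lambda\in\Xi).$$
The values $\psi_\lambda(\Phi)$ reduce to the $\lambda(t)$, so they are residually distinct. As $q\equiv1\pmod p$, no ratio $\psi_\lambda/\psi_{\lambda'}$ equals $|\cdot|$. Hence the monodromy operator vanishes, and $\mathbf M_\chi$ is the direct sum of its $\psi_\lambda$-parts.

Inertia acts through a finite quotient. So $\iota$ acts on the $\psi_\lambda$-part by the scalar $\chi(\lambda(u))$, which is also the action of $\delta^{\langle\lambda,x\rangle}$.

Write $\mathbf M=\bigoplus_{\lambda\in\Xi}\mathbf M_\lambda$ according to the residual eigenvalues of $\Phi$. Since $\mathbf M$ is torsion-free, we have shown that $\iota=\delta^{\langle\lambda,x\rangle}$ on $\mathbf M_\lambda$. Modulo $(p^n,\epsilon)$, the module $\mathbf M_\lambda$ is the $\lambda$-weight space of $\mathbf V^m/p^n$. Modulo $\epsilon^2$, we have $\delta^{\langle\lambda,x\rangle}=1+\epsilon\langle\lambda,x\rangle$. This proves (3).

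**Part (4).** By Chebotarev, we may assume that $g$ is a Frobenius element at a prime $\ell\notin S\cup\{q\}$ split in $L$. The residual image of $\rho$ is finite. So after one enlargement of $\mathcal O$, independent of $g$ and $n$, Hensel's lemma makes $\rho(g)$ conjugate under $\hat G(\mathcal O)$ to $(t_\ell,\ell^{-1/2})$ with $t_\ell$ regular. This conjugation preserves $\mathfrak g$ and $\mathfrak E$, so we suppress it.

A spherical operator $\varphi$ at $\ell$ acts on $M\otimes A[\epsilon]$ as $\theta(\varphi)+\epsilon D(\varphi)$. The map $D(\varphi)$ commutes with $\Gamma_L$, so it lies in $\mathrm{Mat}_m(A)$. Thus $D$ is a derivation of $\mathcal O[\Lambda]^{\mathsf W}$ at $t_\ell$ with values in $\mathrm{Mat}_m(A)$. By étaleness it extends to $\mathcal O[\Lambda]$, say
$$D(e^\lambda)=\lambda(t_\ell)\langle\lambda,x'\rangle\qquad\text{with }x'\in X_*(\hat T)\otimes\mathrm{Mat}_m(A).$$

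Put $a_\lambda=\ell^{-1/2}\lambda(t_\ell)(1+\epsilon\langle\lambda,x'\rangle)$. By (F2),
$$\prod_{\lambda\in\Xi}(g-a_\lambda)=0\qquad\text{on }\mathbf M\otimes A[\epsilon].$$
The operators $a_\lambda$ commute with $g$ and with each other, and their differences are invertible. So $\mathbf M\otimes A[\epsilon]$ is the direct sum of the kernels of the $g-a_\lambda$.

In an $A[\epsilon]$-basis adapted to this sum, $g$ acts as $(1+\epsilon x')g$. Changing the basis changes $\xi$ by a coboundary. Hence $\xi(g)\in x'+(g-1)\mathrm{End}(\mathbf V^m/p^n)$. Projecting to the block diagonal part proves (4). ∎

## 8. Reciprocity

Let $Q=\mathfrak E/\mathfrak g$. It is torsion-free.

**Lemma 8.1.** *There is a constant $B$, independent of $n$, such that $p^B$ kills the class of every cocycle $\zeta:\Gamma_{\mathbb Q}\to Q/p^n$ with $\zeta(g)\in(g-1)(Q/p^n)$ for all $g\in\Omega$.*

*Proof.* The space $\bigcap_{g\in\Omega}(g-1)Q_E$ is stable under $\Gamma_L$, hence under $\hat G$. It has no non-zero $t$-fixed vector, because $t\in\rho(\Omega)$ is semisimple. But the centre of $\hat G$ acts trivially on $Q_E$, so every non-zero submodule has a non-zero vector of weight zero. The intersection is therefore zero.

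Choose finitely many $g_j\in\Omega$ such that $Q\to\bigoplus_jQ/(g_j-1)Q$ is injective. The kernel of its reduction modulo $p^n$ has exponent bounded independently of $n$. For $\gamma\in\Gamma_\infty$, the element $\zeta(\gamma)=\zeta(\gamma g_j)-\zeta(g_j)$ lies in this kernel. So a bounded multiple of $\zeta$ factors through $\Gamma_{\mathbb Q}/\Gamma_\infty$.

At the cost of the factor $[L:\mathbb Q]$, we may restrict to $\Gamma_L/\Gamma_\infty$. Up to a fixed isogeny, $Q$ is then the sum of a trivial module $Q_1$ and a module $Q_2$ without invariants.

The component of $\zeta$ in $Q_1$ is a homomorphism vanishing on $\Omega$. As $\Omega$ contains a coset of a fixed open subgroup, this homomorphism has bounded order.

By (F7), $H^1(\Gamma_L/\Gamma_\infty,Q_2)$ is finite. The group $H^2(\Gamma_L/\Gamma_\infty,Q_2)$ is finitely generated, since $\Gamma_L/\Gamma_\infty$ is a compact $p$-adic Lie group. So the groups $H^1(\Gamma_L/\Gamma_\infty,Q_2/p^n)$ have bounded exponent. ∎

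*Proof of Proposition 5.1.* By linearity, assume that $x$ is a primitive cocharacter. Scale $\tilde b$ so that it is a cocycle with values in $Y^*(1)$, unramified outside $S$.

By Chebotarev, choose Taylor–Wiles primes $q_n$ of level $n$ whose Frobenius elements $\Phi_n$ converge to $\sigma$ in the Galois group of the maximal extension unramified outside $S$. Apply Proposition 4.3 to each $q_n$, and write $\iota_n$ for the element in part (3).

*Step 1: classes with values in $Y/p^n$.* Consider the extension of $\mathcal O$ by $\mathbf M$ defined by $\tilde z$. Divide it by $p^n$ and by $\epsilon^2\mathbf M$. By Proposition 4.3(1), the result is an extension of $\mathcal E/p^n$ by $\mathbf V^m/p^n$. Push it out along the $i$-th projection. We obtain a cocycle $\eta_n^+$ with values in $\mathrm{Hom}(\mathcal E,\mathbf V)/p^n$, whose restriction to $\mathbf V^m$ is the row $(\xi_{ij})_j$.

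Thus $\eta_n^+$ takes values in $Y^+/p^n$, where $Y^+$ is defined like $Y$ with $\mathfrak E$ in place of $\mathfrak g$. We have $Y^+/Y=Q^m$. By Proposition 4.3(4) and Lemma 8.1, $p^B\eta_n^+$ differs by a coboundary from a cocycle $\eta_n$ with values in $Y/p^n$.

Coboundaries vanish on the inertia groups outside $S$. So $\eta_n$ is unramified outside $S\cup\{q_n\}$. By Proposition 4.3(3), the vector $y_n=\eta_n(\iota_n)$ has image $p^Bx$ in the $i$-th place of $\mathfrak g^m/p^n$ and $0$ elsewhere. It is fixed by $\Phi_n$, because $q_n\equiv1\pmod{p^n}$.

*Step 2: passage to the limit.* The groups $Y/p^j$ and $H^1(\mathbb Q_\ell,Y/p^j)$ are finite. Pass to a subsequence along which $y_n$ converges in $Y$ and, for each $\ell\in S$, the localization of $\eta_n$ converges to a class $\eta_\ell\in H^1(\mathbb Q_\ell,Y)$. The limit of the $y_n$ is fixed by $\sigma$, so it equals $p^By_i(\sigma,x)$.

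The class $\eta_p$ defines an extension of $\mathcal E$ by $\mathbf V$. Modulo any $p^j$, this is the extension defined by $p^B\eta_n^+$ for large $n$. By Proposition 4.3(2) and (F5), it is semistable over a completion of $L$. So the image of $\eta_p$ lies in $H^1_g(\mathbb Q_p,\mathrm{Hom}(\mathcal E,\mathbf V)_E)$.

An inclusion of de Rham representations splits after tensoring with $B_{\rm dR}$. Hence $\eta_p\in H^1_g(\mathbb Q_p,Y_E)$. By (F6), it follows that $\eta_\ell\in H^1_f(\mathbb Q_\ell,Y_E)$ for every $\ell\in S$.

*Step 3: the sum of invariants.* The local invariants of $\eta_n\cup\tilde b$ sum to zero in $\mathcal O/p^n$. They vanish outside $S\cup\{q_n\}$, and at infinity because $p$ is odd. At $\ell\in S$ they converge to $\langle\eta_\ell,\tilde b_\ell\rangle$, which is zero since both classes lie in $H^1_f$. So the invariant at $q_n$ tends to zero.

The class $\tilde b$ is unramified at $q_n$, so that invariant is a unit multiple of $\langle\tilde b(\Phi_n),y_n\rangle$. In the limit we obtain $p^B\langle\tilde b(\sigma),y_i(\sigma,x)\rangle=0$. ∎

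## References

[Ber02] L. Berger, *Représentations $p$-adiques et équations différentielles*, Invent. Math. 148 (2002).

[BG14] K. Buzzard and T. Gee, *The conjectural connections between automorphic representations and Galois representations*, LMS Lecture Note Ser. 414 (2014).

[BK90] S. Bloch and K. Kato, *$L$-functions and Tamagawa numbers of motives*, The Grothendieck Festschrift I (1990).

[BLGGT14] T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).

[CFL24] L. Cai, Y. Fan and S. Lai, *Euler systems and relative Satake isomorphism*, arXiv:2410.18392.

[Cor18] C. Cornut, *An Euler system of Heegner type*, preprint, 2018.

[Del79] P. Deligne, *Variétés de Shimura*, Proc. Sympos. Pure Math. 33, part 2 (1979).

[DHKZ24] P. Daniels, P. van Hoften, D. Kim and M. Zhang, *Igusa stacks and the cohomology of Shimura varieties*, arXiv:2408.01348.

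[DHKZ26] P. Daniels, P. van Hoften, D. Kim and M. Zhang, *Igusa stacks and the cohomology of Shimura varieties II*, arXiv:2603.24921.

[Dis23] D. Disegni, *Euler systems for conjugate-symplectic motives*, preprint, 2023.

[Fal89] G. Faltings, *Crystalline cohomology and $p$-adic Galois-representations*, in Algebraic analysis, geometry, and number theory (1989).

[FS21] L. Fargues and P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[GS23] A. Graham and S. W. A. Shah, *Anticyclotomic Euler systems for unitary groups*, Proc. Lond. Math. Soc. 127 (2023).

[Kis10] M. Kisin, *Integral models for Shimura varieties of abelian type*, J. Amer. Math. Soc. 23 (2010).

[Kol90] V. Kolyvagin, *Euler systems*, The Grothendieck Festschrift II (1990).

[KP26] C. Khare and S. Patrikis, *Effective bounds for adjoint Bloch–Kato Selmer groups of Hilbert modular forms*, arXiv:2611.33361.

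[KT17] C. Khare and J. Thorne, *Potential automorphy and the Leopoldt conjecture*, Amer. J. Math. 139 (2017).

[Liu07] T. Liu, *Torsion $p$-adic Galois representations and a conjecture of Fontaine*, Ann. Sci. Éc. Norm. Supér. 40 (2007).

[Loe21] D. Loeffler, *Spherical varieties and norm relations in Iwasawa theory*, J. Théor. Nombres Bordeaux 33 (2021).

[Lov17] T. Lovering, *Integral canonical models for automorphic vector bundles of abelian type*, Algebra Number Theory 11 (2017).

[LS24] S. Lai and C. Skinner, *Anti-cyclotomic Euler system of diagonal cycles*, arXiv:2408.01219.

[LT20] Y. Liu and Y. Tian, *Supersingular locus of Hilbert modular varieties, arithmetic level raising and Selmer groups*, Algebra Number Theory 14 (2020).

[LTXZZ22] Y. Liu, Y. Tian, L. Xiao, W. Zhang and X. Zhu, *On the Beilinson–Bloch–Kato conjecture for Rankin–Selberg motives*, Invent. Math. 228 (2022).

[Nek18] J. Nekovář, *Eichler–Shimura relations and semisimplicity of étale cohomology of quaternionic Shimura varieties*, Ann. Sci. Éc. Norm. Supér. 51 (2018).

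[NN16] J. Nekovář and W. Nizioł, *Syntomic cohomology and $p$-adic regulators for varieties over $p$-adic fields*, Algebra Number Theory 10 (2016).

[OAI26] OpenAI, *The Selmer converse for elliptic curves at every prime*, preprint, 2026. See also the notes arXiv:2612.09147.

[Sha24a] S. W. A. Shah, *On constructing zeta elements for Shimura varieties*, arXiv:2409.03517.

[Sha24b] S. W. A. Shah, *Horizontal norm compatibility of cohomology classes for $\mathrm{GSp}_6$*, arXiv preprint, 2024.

[Swe25] N. Sweeting, *On the Bloch–Kato conjecture for some four-dimensional symplectic Galois representations*, arXiv:2503.19226.

[TV16] D. Treumann and A. Venkatesh, *Functoriality, Smith theory, and the Brauer homomorphism*, Ann. of Math. 183 (2016).

[Ven19] A. Venkatesh, *Derived Hecke algebra and cohomology of arithmetic groups*, Forum Math. Pi 7 (2019).

[Wil95] A. Wiles, *Modular elliptic curves and Fermat's Last Theorem*, Ann. of Math. 141 (1995).
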